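# Schubert positivity of flagged LLT polynomials and nonsymmetric Macdonald positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blasiak, Haiman, Morse, Pun and Seelinger proved that flagged LLT polynomials and modified nonsymmetric Macdonald polynomials are monomial positive. Their conjectured strengthening, Demazure atom positivity, is false. We prove that both families are positive in the basis dual to the Schubert polynomials. This gives a nonsymmetric positivity theorem that contains Macdonald positivity. We deduce the unimodal atom positivity conjecture of the same authors and Lapointe's $m$-symmetric Macdonald positivity conjecture.

## 1. Introduction

### Previous results

The paper [B] introduces flagged LLT polynomials $\mathcal G_{\nu,\sigma}$ and modified $r$-nonsymmetric Macdonald polynomials $\mathsf H_{\eta|\mu}$. Its main result [B, Theorem 7.6.6] writes $\mathsf H_{\eta|\mu}$ as a positive sum of flagged LLT polynomials. It follows that $\mathsf H_{\eta|\mu}$ is monomial positive and Weyl symmetrizes to the modified Macdonald polynomial $H_{(\eta;\mu)_+}$.

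Three proposed nonsymmetric extensions of the Schur positivity theorems of [H, GH] are relevant here.

1. **Atom positivity** of $\mathcal G_{\nu,\sigma}$ for ordinary skew shapes and standard $\sigma$ [B, Conjecture 6.6.1], and stable atom positivity of $\mathsf H_{\eta|\mu}$. Alexandersson [A] disproved both.
2. **Positivity of the atom coefficients with unimodal or anti-unimodal index**, for all $(\nu,\sigma)$ [B, Conjecture 6.6.2]. The dominant and antidominant cases are proved in [B].
3. **Lapointe's $m$-symmetric Macdonald positivity conjecture** [L]. The case $m=0$ is Haiman's theorem, and Lapointe and Pena [LP] proved the case $t=1$.

To my knowledge, the last two have remained open. We prove both, as consequences of a corrected form of the first.

### New results

For $\alpha\in\mathbb N^l$, let $\alpha^{op}$ be its reverse. Let $\mathfrak S_\alpha$ be the Schubert polynomial with Lehmer code $\alpha$, let $\mathcal D_\alpha$ be the Demazure character, and let $\mathcal A_\alpha$ be the atom. In
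$$\prod_{i+j\le l+1}\frac1{1-x_iz_j}=\sum_{\gamma\in\mathbb N^l}\mathcal A_\gamma(x)\,\mathcal D_{\gamma^{op}}(z)=\sum_{\gamma\in\mathbb N^l}\mathcal B_\gamma(x)\,\mathfrak S_{\gamma^{op}}(z),\tag{1}$$
the first equality is Lascoux's Cauchy identity [B, Proposition 2.11.2]. The second defines a basis $\{\mathcal B_\gamma\}$ of $\mathbb Z[x_1,\dots,x_l]$.

**Theorem A.** For all flagged LLT data $(\nu,\sigma)$, including ragged-right $\nu$ and nonstandard $\sigma$,
$$\mathcal G_{\nu,\sigma}[x_1,\dots,x_l;t]\in\sum_\gamma\mathbb N[t]\,\mathcal B_\gamma .$$
More precisely, there is a graded module $N=\bigoplus_d N_d$ over the Lie algebra of upper triangular $l\times l$ matrices, with graded character $\mathcal G_{\nu,\sigma}[z_l,\dots,z_1;t]$, such that the coefficient of $\mathcal B_\gamma$ is
$$\sum_d t^d\dim\operatorname{Hom}(\mathcal S_{\gamma^{op}},N_d).$$
Here $\mathcal S_\alpha$ is the Kraśkiewicz–Pragacz module with character $\mathfrak S_\alpha$.

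Section 2 defines a stable version $\mathcal B_{\gamma|\lambda}(x,Y)$. It is a nonnegative combination of products $x^as_\mu(Y)$. It Weyl symmetrizes to $s_{(\gamma;\lambda)}$ if $(\gamma;\lambda)$ is a partition, and to $0$ otherwise.

**Theorem B.** For every $\eta\in\mathbb N^r$ and partition $\mu$,
$$\mathsf H_{\eta|\mu}(x,Y;q,t)=\sum_{\gamma,\lambda}\mathsf K_{\gamma|\lambda,\,\eta|\mu}(q,t)\,\mathcal B_{\gamma|\lambda}(x,Y),\qquad \mathsf K_{\gamma|\lambda,\,\eta|\mu}\in\mathbb N[q,t].$$
If $(\gamma;\lambda)$ is a partition, this coefficient is the Kostka–Macdonald coefficient $K_{(\gamma;\lambda),(\eta;\mu)_+}(q,t)$.

**Theorem C.**

(a) The coefficient of $\mathcal A_\gamma$ in any $\mathcal G_{\nu,\sigma}[x;t]$ lies in $\mathbb N[t]$ if $\gamma^{op}$ is the code of a vexillary permutation. Moreover, [B, Conjecture 6.6.2] is true.

(b) Stable atom positivity of $\mathsf H_{\eta|\mu}$ holds for $r=1$.

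(c) Every $\mathfrak S_\alpha(x_l,\dots,x_1)$ is an $\mathbb N[t]$-combination of the nonsymmetric Hall–Littlewood polynomials $F_\kappa(x;t)$ of [B, §5.2].

**Theorem D.** Lapointe's conjecture holds: $K_{\Omega\Lambda}(q,t)\in\mathbb N[q,t]$ for all $m$-partitions $\Omega,\Lambda$.

For example, $\mathcal B_{002}=x_2x_3+x_3^2$ and $\mathcal B_{011}=x_2x_3$. So $x_3^2$, whose Weyl symmetrization is zero, is not $\mathcal B$-positive. Thus $\mathcal B$-positivity is strictly stronger than monomial positivity together with Schur positivity of the symmetrization.

In [B, Example 6.6.4(ii)], the coefficient of $\mathcal A_{1010}$ is $t^2+t^3-t^4$. Since $\mathfrak S_{0101}=\mathcal D_{0101}+\mathcal D_{0200}$, the coefficient of $\mathcal B_{1010}$ is $t^2+t^3$.

### Method

We construct projective modules over a Khovanov–Lauda–Rouquier (KLR) algebra from rational functions with prescribed poles, and tensor them with a homogeneous module of Kleshchev and Ram. The pole conditions are modeled on the GKM description of Hessenberg varieties [T]. The moving-point argument is modeled on Webster's weighted KLR algebras [We]. The last step uses Watanabe's tilting modules [Wat]. We do not use the Schur positivity of LLT or Macdonald polynomials.

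## 2. The pairing and the stable basis

The space $\mathcal{FL}_l$ of flagged symmetric functions has basis
$$\mathfrak h_a=\prod_i h_{a_i}[X_1+\dots+X_i],\qquad a\in\mathbb N^l.$$
Setting $X_i=x_i$ identifies it with the polynomial ring [B, Lemma 3.1.5]. In this way we regard $\mathcal A_\gamma$ and $\mathcal B_\gamma$ as elements of $\mathcal{FL}_l$. Put
$$\mathcal K(X,z)=\sum_a\mathfrak h_a(X)\,z^{a^{op}}=\prod_{i=1}^l\ \prod_{x\in X_i}\ \prod_{j\le l+1-i}\frac1{1-xz_j}.$$
Pair $\mathcal{FL}_l$ with polynomials in $z$ by $\langle\mathfrak h_a,z^{b^{op}}\rangle=\delta_{ab}$. Then
$$f(X)=\langle f,\mathcal K(X,z)\rangle=\sum_\gamma\langle f,\mathcal D_{\gamma^{op}}\rangle\mathcal A_\gamma=\sum_\gamma\langle f,\mathfrak S_{\gamma^{op}}\rangle\mathcal B_\gamma.\tag{2}$$
Write $f[x,Y]=f[x_1,\dots,x_r,Y,0,\dots,0]$. For $\gamma\in\mathbb N^r$ and a partition $\lambda$, padded with zeros, set
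$$\mathcal B_{\gamma|\lambda}=\mathcal B_{(\gamma;\lambda)}[x,Y].$$

**Lemma 1.**

(a) $\mathcal B_{(\gamma,0)}=\mathcal B_\gamma$. In particular, the padding is irrelevant.

(b) $\mathcal B_{(\gamma;\mu)}[x,Y]=0$ unless $\mu$ is weakly decreasing. The $\mathcal B_{\gamma|\lambda}$ form a $\mathbb Z$-basis of $\mathbb Z[x_1,\dots,x_r]\otimes\Lambda(Y)$, and each is a nonnegative combination of the $x^as_\mu(Y)$.

(c) The Weyl symmetrization of $\mathcal B_{\gamma|\lambda}$ is $s_{(\gamma;\lambda)}$ if $(\gamma;\lambda)$ is a partition, and $0$ otherwise.

*Proof.* (a) Setting $z_1=0$ in the kernel for $l+1$ gives the kernel for $l$ in the variables $z_2,\dots,z_{l+1}$. This substitution kills $\mathfrak S_\alpha$ if $\alpha_1>0$, and it sends $\mathfrak S_{(0,\alpha)}$ to $\mathfrak S_\alpha(z_2,\dots,z_{l+1})$.

(b) For $l=r+k$, the kernel specializes to
$$\sum_{a,\mu}x^as_\mu(Y)\cdot s_\mu(z_1,\dots,z_k)\prod_{i\le r}h_{a_i}(z_1,\dots,z_{l+1-i}).$$
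The polynomials in $z$ appearing here, with $\ell(\mu)\le k$, form a $\mathbb Z$-basis of the polynomials symmetric in $z_1,\dots,z_k$. So do the $\mathfrak S_\alpha$ with $\alpha_1\le\dots\le\alpha_k$. Taking $k$ large gives the vanishing and basis assertions. Positivity holds because the members of the first basis are products of Schubert polynomials, and hence Schubert positive.

(c) Weyl symmetrization sends $f[x,Y]$ to $f[x_1+\dots+x_r+Y,0,\dots,0]$ by [B, Lemma 7.8.1]. Now use the computation in (b) with $r=0$, together with $\mathfrak S_{\lambda^{op}}=s_\lambda$. ∎

## 3. Flagged tableaux as linear orders

Fix data $(\nu,\sigma)$ with $l$ rows and $n$ boxes. We recall what we need from [B, §6.1].

In each component of $\nu$, row $j$ (numbered upwards) consists of the boxes whose contents lie in an interval $(a_j,b_j]$, possibly empty. The $a_j$ strictly decrease and the $b_j$ weakly decrease. Each row is followed by a *flag box* of content $b_j+1$. The permutation $\sigma$ numbers the flag boxes $\phi_1,\dots,\phi_l$ so that a flag box of larger content has a smaller number.

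Let $V$ be the set of boxes of $\nu$, and let $V^+=V\sqcup\{\phi_1,\dots,\phi_l\}$. For $u\in V^+$ in the $i$-th component, put
$$c(u)=\operatorname{content}(u)+i/(l+1).$$
Identify $V$ with $[n]$ in increasing order of $c$, breaking ties by increasing row. We will use the following fact:
$$\text{if }u\in V\text{ and }c(u)\ge c(\phi_p),\text{ then the row of }u\text{ has flag number}<p.\tag{3}$$
Indeed, the flag box of that row has larger content than $\phi_p$.

Let $\mathcal T$ be the set of linear orders $\prec$ on $V^+$ in which each $u\in V$ precedes its right neighbor and follows its lower neighbor in $V^+$, if it has one. For $\pi\in\mathcal T$, put
$$\operatorname{inv}\pi=\#\{(u,v)\in V\times V^+:\ 0<c(v)-c(u)<1,\ v\prec u\}.$$

Let $w\in S_n$, and let $\mathbf s\in[l+1]^n$ be weakly increasing. Define the order $\pi(w,\mathbf s)$ on $V^+$ as follows: $V$ is ordered by the values of $w$, the flag boxes satisfy $\phi_1\prec\dots\prec\phi_l$, and $u\prec\phi_p$ if and only if $s_{w(u)}\le p$.

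By [B, Proposition 6.3.2], $\mathcal G_{\nu,\sigma}\in\mathcal{FL}_l$. Apply the tableau formula [B, Theorem 6.4.10 and Lemma 6.4.5] with $X_p=\sum_{s_k=p}x_k$, and extract the coefficient of $x_1\cdots x_n$. By (2), this gives
$$\Big\langle\mathcal G_{\nu,\sigma},\ \prod_{k=1}^n(z_1+\dots+z_{l+1-s_k})\Big\rangle=\sum_{w:\ \pi(w,\mathbf s)\in\mathcal T}t^{\operatorname{inv}\pi(w,\mathbf s)}.\tag{4}$$
Both sides vanish if some $s_k=l+1$.

Give $u\in V$ the *color* $c(u)$, and give each flag box a new color of its own. Write $u\to v$ if $u\in V$, $v\in V^+$ and $c(v)=c(u)+1$. We then call $u$ and $v$ *linked*. This defines a quiver on the set of colors.

A *word* is a linear order on $V^+$ that agrees with the numerical order on each color class. Words correspond bijectively to their color sequences.

**Lemma 2.** Every $\pi\in\mathcal T$ is a word. Two linked elements have the same relative order in all $\pi\in\mathcal T$. Between two elements of equal color there are at least two elements linked to them. Finally, $\mathcal T$ is stable under swapping consecutive unlinked elements of different colors.

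*Proof.* Fix a component and a content $d$ that occurs among its boxes in $V$. The rows containing a box $u_j\in V$ of content $d$ are those with $a_j<d\le b_j$. They form an interval $[j_0,j_1]$. The rows containing an element $v_j\in V^+$ of content $d+1$ are those with $a_j\le d\le b_j$. These are the same rows, possibly together with row $j_0-1$.

The element $v_j$ is the right neighbor of $u_j$ and the lower neighbor of $u_{j+1}$. So every order in $\mathcal T$ contains the chain
$$(v_{j_0-1}\prec)\ u_{j_0}\prec v_{j_0}\prec u_{j_0+1}\prec\dots\prec u_{j_1}\prec v_{j_1}.$$
This proves the first two assertions.

For $j_0\le j<j_1$, the left neighbor of $u_{j+1}$ belongs to $V$, because $a_{j+1}<a_j$. It lies directly above $u_j$. This box and $v_j$ both lie between $u_j$ and $u_{j+1}$, which proves the third assertion. The last holds because the conditions defining $\mathcal T$ involve only linked pairs. ∎

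## 4. The modules

### 4.1 Rational functions with prescribed poles

Let $Q=\mathbb C[\xi_u:u\in V^+]$, graded by $\deg\xi_u=1$. Put
$$\Gamma=\{(u,v):1\le u<v\le n\}\cup\{(u,\phi_p):u\in V,\ p\in[l]\}.$$
For $\mathbf s\in[l+1]^n$ and $w\in S_n$, define the set of *inversions*
$$I_{\mathbf s}(w)=\{(u,v):u<v,\ w(u)>w(v)\}\cup\{(u,\phi_p):s_{w(u)}>p\}\subseteq\Gamma.$$
For weakly increasing $\mathbf s$, these are the pairs $(u,v)\in\Gamma$ with $v\prec u$ in $\pi(w,\mathbf s)$.

Let $E\subseteq\Gamma$, and let $U\subseteq S_n$ be an upper set in Bruhat order. Define $P^U_{\mathbf s}(E)$ to be the graded $Q$-module of functions $D:U\to\operatorname{Frac}Q$ satisfying two conditions.

- **(P1)** $D(w)$ has at most simple poles. They lie along hyperplanes $\xi_u=\xi_v$ with $(u,v)\in E$ and either $v\in V$ or $(u,v)\in I_{\mathbf s}(w)$.
- **(P2)** If $u\ne v$ are in $V$ and both $w$ and $w\circ(u\,v)$ are in $U$, then $D(w)+D(w\circ(u\,v))$ has no pole along $\xi_u=\xi_v$.

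We omit $U$ when $U=S_n$. Set
$$\Delta_{\mathbf s,E}(w)=\prod_{(u,v)\in E\cap I_{\mathbf s}(w)}(\xi_u-\xi_v).$$
A *flow-up element for $w$* is a homogeneous $D\in P_{\mathbf s}(E)$ that is supported on $\{w'\le w\}$ and has $D(w)=\pm1/\Delta_{\mathbf s,E}(w)$.

**Lemma 3.** If $w\in U$ and $D\in P^U_{\mathbf s}(E)$ vanishes at all $w'>w$, then $\Delta_{\mathbf s,E}(w)D(w)\in Q$. Consequently, if $D_w$ is a flow-up element for $w$ for each $w\in U$, then the restrictions $D_w|_U$ form a $Q$-basis of $P^U_{\mathbf s}(E)$.

*Proof.* If $u<v$ and $w(u)<w(v)$, then $w\circ(u\,v)>w$. So (P2) excludes a pole of $D(w)$ along $\xi_u=\xi_v$. Together with (P1), this proves the first claim. The second follows by triangularity. ∎

A permutation $g$ of $V$ acts by $(gD)(w)=g\big(D(wg)\big)$, where $g\xi_u=\xi_{g(u)}$.

**Lemma 4.**

1. If $(u,v)\notin E$, then $P_{\mathbf s}(E)\subseteq P_{\mathbf s}(E\cup\{(u,v)\})$. If also $(u,v)\notin I_{\mathbf s}(w)$, this inclusion preserves flow-up elements for $w$.
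2. If $(u,v)\in E$, then multiplication by $\xi_u-\xi_v$ maps $P_{\mathbf s}(E)$ to $P_{\mathbf s}(E\setminus\{(u,v)\})$. If also $(u,v)\in I_{\mathbf s}(w)$, it preserves flow-up elements for $w$.
3. Let $\rho=(u\ \,u+1)$. Suppose that $(u,u+1)\in E$ and that $E$ is $\rho$-stable as a set of unordered pairs. Then $\partial_u=(\xi_u-\xi_{u+1})^{-1}(1-\rho)$ preserves $P_{\mathbf s}(E)$. If $w(u)<w(u+1)$, it sends flow-up elements for $w$ to flow-up elements for $w\rho$.

*Proof.* Parts 1 and 2 are immediate from the definitions.

In part 3, $\rho$ preserves $P_{\mathbf s}(E)$, so only the hyperplane $\xi_u=\xi_{u+1}$ needs checking. The functions $g=D(w)+D(w\rho)$ and $h=(\xi_u-\xi_{u+1})D(w)$ are regular along it, and hence so are their divided differences. We have
$$(\xi_u-\xi_{u+1})(\partial_uD)(w)=\partial_uh-\rho g,\qquad(\partial_uD)(w)+(\partial_uD)(w\rho)=\partial_ug.$$
These identities give (P1) and (P2).

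Now suppose $w<w\rho$ and $D$ is a flow-up element for $w$. By the lifting property of Bruhat order, $\partial_uD$ is supported on $\{w'\le w\rho\}$. Its value at $w\rho$ is $-\rho(D(w))/(\xi_u-\xi_{u+1})$. This has the required form, because $I_{\mathbf s}(w\rho)=\rho I_{\mathbf s}(w)\sqcup\{(u,u+1)\}$. ∎

For a word $\pi$, put
$$E_\pi=\{(u,v)\in\Gamma:c(v)-c(u)<1\}\cup\{(u,v):u\to v,\ v\prec u\text{ in }\pi\}.$$
Let $\operatorname{pos}_\pi(u)$ be the position of $u$ in $\pi$, and set $\theta=c+\epsilon\operatorname{pos}_\pi$ for small $\epsilon>0$. Then $\theta_1<\dots<\theta_n$, no difference $\theta_v-\theta_u$ equals $1$, and
$$E_\pi=E(\theta):=\{(u,v)\in\Gamma:\theta_v-\theta_u<1\}.\tag{5}$$

**Lemma 5.** If $\mathbf s$ is weakly increasing, then $P_{\mathbf s}(E_\pi)$ contains a flow-up element for every $w\in S_n$.

*Proof.* Perturb $\theta$ in (5), without changing $E(\theta)$, so that its coordinates and $1$ are linearly independent over $\mathbb Q$. For each $u\in V^+$, place a particle at
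$$\theta_u+h\operatorname{pos}_{\pi(w,\mathbf s)}(u),$$
and let $h$ decrease from a large value to $0$. The particle of $u\in V$ carries the letter $w(u)$.

At each time, number the lettered particles $1,\dots,n$ from left to right. Their letters then form a current permutation, and (5) defines a current set $E$. By genericity, these data change by one event at a time.

Initially the permutation is the identity and $E=I_{\mathbf s}(\mathrm{id})$. The function supported at $\mathrm{id}$ with value $1/\Delta_{\mathbf s,E}(\mathrm{id})$ is a flow-up element.

For a current pair $(u,v)\in\Gamma$, the position of $v$ minus the position of $u$ is increasing if the pair is an inversion, and decreasing otherwise. So a pair enters $E$ only as a non-inversion, and leaves $E$ only as an inversion. Two lettered particles collide only as a non-inversion. At a collision they form a pair in $E$, and $E$ is symmetric in them.

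Thus Lemma 4 carries the flow-up element through every event. At $h=0$ the data are $w$ and $E_\pi$. ∎

### 4.2 The KLR action

Let $G$ be the group of color-preserving permutations of $V$. Consider matrices indexed by words, with entries in $\operatorname{Frac}Q\rtimes G$. Let $R$ be the subalgebra generated by $Q$, the diagonal idempotents $1_\pi$, and the following *crossings*, one for each pair of consecutive elements of a word $\pi$.

- If the two elements have the same color, they are $u$ and $u+1$. The crossing is $\partial_u$, from $\pi$ to $\pi$.
- Otherwise the crossing goes from $\pi$ to the word with the two elements swapped. It is $\xi_u-\xi_v$ if the elements are $v\prec u$ with $u\to v$, and it is $1$ in all other cases.

Grade $R$ by the degree of rational functions. This is the KLR algebra of our quiver in its faithful polynomial representation [KL, §2.3; Ro, §3.2]. We use two standard facts.

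**Basis theorem** [KL, Theorem 2.5; Ro, Theorem 3.7]. For each color-preserving matching of the positions of $\pi'$ with those of $\pi$, choose a product of crossings that realizes it and in which no two strands cross twice. These products form a basis of $1_\pi R1_{\pi'}$ as a left $Q$-module. The matchings are indexed by $G$.

**Homogeneous modules** [KR, Theorem 3.4]. A set of words with the last two properties in Lemma 2 is the basis of an $R$-module. The $1_\pi$ act as coordinate projections, and crossings of distinct unlinked colors swap the two letters. The $\xi_u$ and all other crossings act as zero.

Let $L$ be this module for $\mathcal T$, placed in degree $0$. We make it a right module using the standard anti-involution of $R$.

By Lemma 4, $P_{\mathbf s}=\bigoplus_\pi P_{\mathbf s}(E_\pi)$ is a graded left $R$-module. Suppose that $\mathbf s$ is weakly increasing and $UG=U$. By Lemmas 3 and 5, restriction maps $P_{\mathbf s}$ onto $P^U_{\mathbf s}=\bigoplus_\pi P^U_{\mathbf s}(E_\pi)$, which is therefore a quotient $R$-module.

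Call $w$ *minimal* if it is increasing on each color class, that is, if $\pi(w,\mathbf s)$ is a word. Each coset $wG$ has exactly one minimal element. For each minimal $w$, choose a flow-up element $D_w\in P_{\mathbf s}(E_{\pi(w,\mathbf s)})$.

**Proposition 6.** Let $\mathbf s$ be weakly increasing and $UG=U$. The map
$$\bigoplus_{w\in U\text{ minimal}}R\,1_{\pi(w,\mathbf s)}\longrightarrow P^U_{\mathbf s},\qquad 1_{\pi(w,\mathbf s)}\mapsto D_w|_U,$$
is an isomorphism. In particular, $P^U_{\mathbf s}$ is projective.

*Proof.* Apply a basis element of $1_\pi R1_{\pi(w,\mathbf s)}$ to $D_w$, one crossing at a time. At each stage the strands are identified with $V^+$ through the current word. The strand that started at $u\in V$ carries the letter $w(u)$, and this defines a current permutation. A pair $(u,v)\in\Gamma$ is a current inversion exactly when the strand now at $v$ started before the strand now at $u$.

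Two strands about to cross are still in their initial order. Hence the relevant inversion hypothesis of Lemma 4 holds at each crossing of equal or linked colors. All other crossings change neither the function nor the set $E$.

The result is therefore a flow-up element in $P_{\mathbf s}(E_\pi)$. As the basis element varies, we obtain one for each element of $wG$. By Lemma 3, our map sends a $Q$-basis to a $Q$-basis. ∎

For all $\mathbf s\in[l+1]^n$, define
$$M_{\mathbf s}=L\otimes_RP_{\mathbf s}.$$
For weakly increasing $\mathbf s$, Proposition 6 gives a basis of $M_{\mathbf s}$ indexed by the $w$ with $\pi=\pi(w,\mathbf s)\in\mathcal T$. The basis vector of $w$ has degree $-|E_\pi\cap I_{\mathbf s}(w)|$. We count the pairs $(u,v)$ in this intersection.

- Those with $0<c(v)-c(u)<1$ number $\operatorname{inv}\pi$.
- Those with $c(v)-c(u)=1$ number $d_0$, a constant independent of $\pi$ by Lemma 2.
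- There are none with $c(v)\le c(u)$, by minimality of $w$ and by (3).

Regrade by calling degree $-d_0-d$ degree $d$. Then (4) becomes
$$\dim_tM_{\mathbf s}=\Big\langle\mathcal G_{\nu,\sigma},\ \prod_k(z_1+\dots+z_{l+1-s_k})\Big\rangle.\tag{6}$$

There are two kinds of degree-preserving $R$-linear maps between the modules $P_{\mathbf s}$. First, $P_{\mathbf s}\subseteq P_{\mathbf s'}$ whenever $\mathbf s\le\mathbf s'$ coordinatewise. Second, a permutation $\tau\in S_n$ *of the letters* gives an isomorphism $P_{\mathbf s}\to P_{\mathbf s\circ\tau^{-1}}$ by $(\tau D)(w)=D(\tau^{-1}w)$.

These maps are compatible with each other, and they induce maps between the $M_{\mathbf s}$. In particular, (6) holds for every $\mathbf s$, and $M_{\mathbf s}=0$ if some $s_k=l+1$.

### 4.3 The key exact sequence

**Proposition 7.** Let $p\in[l]$. Suppose that $\mathbf s^0,\mathbf s^1,\mathbf s^2$ agree except in two positions, where their entries are $(p,p)$, $(p,p+1)$ and $(p+1,p+1)$ respectively. Let $\tau$ transpose these positions, and let the superscripts $\pm$ denote its eigenspaces. Then
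$$0\to M_{\mathbf s^0}^-\longrightarrow M_{\mathbf s^1}\xrightarrow{\,1+\tau\,}M_{\mathbf s^2}^+\to0$$
is exact.

*Proof.* After permuting letters, we may assume that all three sequences are weakly increasing and that the two positions are $k,k+1$. Let
$$U=\{w:\ c(u)<c(\phi_p)\text{ whenever }w(u)\ge k\}.$$
This is an upper set in Bruhat order, because $\{u:c(u)<c(\phi_p)\}$ is an initial segment of $[n]$. Also $\tau U=U=UG$.

By (3), $\pi(w,\mathbf s^i)\in\mathcal T$ implies $w\in U$. So Proposition 6 shows that restriction identifies $M_{\mathbf s^i}$ with $L\otimes_RP^U_{\mathbf s^i}$.

It therefore suffices to prove that, for each $E=E_\pi$, the sequence
$$0\to P^U_{\mathbf s^0}(E)^-\longrightarrow P^U_{\mathbf s^1}(E)\xrightarrow{\,1+\tau\,}P^U_{\mathbf s^2}(E)^+\to0\tag{7}$$
is exact. Indeed, the sum of these sequences over $\pi$ ends in a projective $R$-module. So it splits, and it remains exact after tensoring with $L$.

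*Exactness on the left and in the middle.* The first map is an inclusion. Suppose that $D\in P^U_{\mathbf s^1}(E)$ and $\tau D=-D$. The only pole of $D(w)$ that is allowed by $\mathbf s^1$ but not by $\mathbf s^0$ is along $\xi_u=\xi_{\phi_p}$, where $w(u)=k+1$. But $D(w)=-D(\tau w)$ and $\tau w(u)=k$, so this pole does not occur. Hence $D\in P^U_{\mathbf s^0}(E)^-$.

*Surjectivity.* Take $w\in U$ with $w<w':=\tau w$. Put $u=w^{-1}(k)$ and $v=w^{-1}(k+1)$, so that $u<v$ and $w'=w\circ(u\,v)$. Write $\Delta=\Delta_{\mathbf s^2,E}(w)$. We first claim:

$(*)$ If $D\in P^U_{\mathbf s^2}(E)^+$ vanishes at all elements above $w'$, then $\Delta\cdot D(w')\in Q$.

Indeed, $I_{\mathbf s^2}(w')=I_{\mathbf s^2}(w)\sqcup\{(u,v)\}$. By (P2), $2D(w')=D(w)+D(w')$ has no pole along $\xi_u=\xi_v$. So $(*)$ follows from Lemma 3.

A maximal element of the support of a $\tau$-invariant function always has the form $w'$ above. Moreover, the Bruhat interval below $w'$ is $\tau$-stable. By $(*)$ and triangularity, it is enough to find $D'\in P_{\mathbf s^1}(E)$, supported on that interval, such that $D'(w)+D'(w')$ is a nonzero constant times $1/\Delta$.

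*Case 1: $(u,\phi_p)\notin E$.* Since $I_{\mathbf s^2}(w)=I_{\mathbf s^1}(w)\sqcup\{(u,\phi_p)\}$, we have $\Delta_{\mathbf s^1,E}(w)=\Delta$. Take $D'$ to be a flow-up element for $w$.

*Case 2: $(u,\phi_p)\in E$.* Since $w\in U$,
$$c(\phi_p)-1\le c(u)\le c(v)<c(\phi_p).$$
Hence $(u,v)\in E$. Also $(v,\phi_p)\in E$ by (5), because $\theta_v>\theta_u$. Take $D'$ to be a flow-up element for $w'$. We have
$$I_{\mathbf s^1}(w')=\big(I_{\mathbf s^2}(w)\setminus\{(v,\phi_p)\}\big)\sqcup\{(u,v)\},$$
so $\deg D'=-\deg\Delta$. Applying $(*)$ to $(1+\tau)D'$ shows that $D'(w)+D'(w')$ is a constant times $1/\Delta$. The constant is nonzero, because $D'(w')$ has a pole along $\xi_u=\xi_{\phi_p}$, whereas $D'(w)$ has none by (P1). ∎

## 5. Proof of Theorem A

Let $\mathfrak b$ be the associative algebra of upper triangular $l\times l$ complex matrices, with matrix units $e_{ij}$. Its indecomposable projective modules are $F_i=\mathfrak be_{ii}\cong\mathbb C^i$. Put $F_0=0$ and $F_{\mathbf i}=F_{i_1}\otimes\dots\otimes F_{i_n}$. Define
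$$A=\mathfrak b^{\otimes n}\rtimes S_n,\qquad\varepsilon=\frac1{n!}\sum_{\tau\in S_n}\tau,\qquad\mathbb S=\varepsilon A\varepsilon\cong(\mathfrak b^{\otimes n})^{S_n}.$$
The algebra $\mathbb S$ is the Borel Schur algebra, that is, the image of the enveloping algebra $U(\mathfrak b)$ in $\operatorname{End}((\mathbb C^l)^{\otimes n})$. All modules in this section are finite dimensional.

Write $M[\mathbf i]=M_{\mathbf s}$, where $s_k=l+1-i_k$. Thus $M[\mathbf i]=0$ if some $i_k=0$. The maps of §4.2 make
$$M=\bigoplus_{\mathbf i\in[l]^n}M[\mathbf i]$$
a graded $A$-module, in which $e_{i_1j_1}\otimes\dots\otimes e_{i_nj_n}$ acts by the map $M[\mathbf j]\to M[\mathbf i]$ induced by inclusion. Define $N=\varepsilon M$, a graded $\mathbb S$-module.

**Lemma 8.** We have $\operatorname{Hom}_{\mathbb S}(F_{\mathbf i},N)\cong M[\mathbf i]$ as graded spaces, and $\operatorname{Ext}^j_{\mathbb S}(F_{\mathbf i},N)=0$ for $j>0$.

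*Proof.* We first show that $\operatorname{Ext}^*_A(Z,M)=0$ whenever $\varepsilon Z=0$. We may assume that $Z$ is simple. Then $Z$ is induced from a module $\mathbb C_{\mathbf i}\otimes W$ over $\mathfrak b^{\otimes n}\rtimes\Sigma$. Here $\mathbf i$ is weakly increasing, $\Sigma$ is its stabilizer, $\mathbb C_{\mathbf i}=\bigotimes_k F_{i_k}/F_{i_k-1}$, and $W$ is an irreducible $\Sigma$-module. The condition $\varepsilon Z=0$ says that $W$ is nontrivial. We have
$$\operatorname{Ext}_A^*(Z,M)=\operatorname{Hom}_\Sigma\big(W,\operatorname{Ext}^*_{\mathfrak b^{\otimes n}}(\mathbb C_{\mathbf i},M)\big).$$
So it suffices to show that each adjacent transposition $\tau\in\Sigma$ acts trivially on the inner Ext groups.

Compute these groups with the projective resolution $\bigotimes_k(F_{i_k-1}\to F_{i_k})$, on which $\Sigma$ acts with Koszul signs. Filter the resulting Hom complex by its degree in the $n-2$ factors not moved by $\tau$. The associated graded complex is a sum of shifts of complexes
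$$M[i,i,\mathbf j]\to M[i,i-1,\mathbf j]\oplus M[i-1,i,\mathbf j]\to M[i-1,i-1,\mathbf j],$$
where we write the two moved positions first. The transposition exchanges the two middle summands, and its action on the last term has an extra sign. Its $(-1)$-eigenspace is therefore
$$M[i,i,\mathbf j]^-\to M[i,i-1,\mathbf j]\xrightarrow{1+\tau}M[i-1,i-1,\mathbf j]^+.$$
This complex is acyclic by Proposition 7, which proves the vanishing.

Now let $Z$ be any $A$-module, and let $C_\bullet$ be a projective resolution of $\varepsilon Z$ over $\mathbb S$. Then $A\varepsilon\otimes_{\mathbb S}C_\bullet$ is a complex of projective $A$-modules mapping to $Z$. The homology of the cone of this map is killed by $\varepsilon$. By the vanishing just proved,
$$\operatorname{Ext}^*_A(Z,M)\cong H^*\operatorname{Hom}_A(A\varepsilon\otimes_{\mathbb S}C_\bullet,M)=\operatorname{Ext}^*_{\mathbb S}(\varepsilon Z,N).\tag{8}$$
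Take the projective module $Z=A(e_{i_1i_1}\otimes\dots\otimes e_{i_ni_n})$. It satisfies $\varepsilon Z\cong F_{\mathbf i}$ and $\operatorname{Hom}_A(Z,M)=M[\mathbf i]$. ∎

The algebra $A$ has global dimension at most $n$, and every $\mathbb S$-module has the form $\varepsilon Z$. By (8), the Euler characteristic
$$\chi(C)=\sum_j(-1)^j\dim_t\operatorname{Ext}^j_{\mathbb S}(C,N)$$
is therefore a finite sum. Simple $\mathbb S$-modules are one dimensional and are determined by their weights. So $\chi(C)$ is a linear function of $\operatorname{ch}C$.

The characters of the $F_{\mathbf i}$ span the homogeneous polynomials of degree $n$. Hence Lemma 8 and (6) give
$$\chi(C)=\langle\mathcal G_{\nu,\sigma},\operatorname{ch}C\rangle\quad\text{for every }C.\tag{9}$$
The functor that takes the weight space of weight $a$ is represented by the projective module $\bigotimes_i\operatorname{Sym}^{a_i}F_i$. Applying (9) and (2) to this module gives $\operatorname{ch}N=\mathcal G_{\nu,\sigma}[z_l,\dots,z_1;t]$.

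We now use the following theorem of Watanabe [Wat, §§3–4]. The Kraśkiewicz–Pragacz modules of the permutations in $S_{l'}$ are the standard objects of a highest weight category of weight modules over the upper triangular $l'\times l'$ matrices. The module
$$\textstyle\bigwedge^\bullet(\mathbb C^{l'-1}\oplus\dots\oplus\mathbb C^1)$$
is a full tilting object of this category. By Ringel's theorem [Ri], every standard object of a highest weight category has a finite coresolution by tilting objects.

Given $\alpha\in\mathbb N^l$ with $|\alpha|=n$, choose $l'$ large and take such a coresolution of $\mathcal S_\alpha$. Keep only the weight spaces whose weights have degree $n$ and are supported on the first $l$ coordinates. This operation is exact and leaves $\mathcal S_\alpha$ unchanged. In a tensor product, it replaces each $\mathbb C^j$ by $F_{\min(j,l)}$. We obtain an exact sequence of $\mathbb S$-modules
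$$0\to\mathcal S_\alpha\to C^0\to\dots\to C^h\to0,$$
in which each $C^j$ is a direct summand of a sum of modules $F_{\mathbf i}$.

The property $\operatorname{Ext}^{>0}_{\mathbb S}(-,N)=0$ passes to the kernel of a surjection between two modules that have it. By Lemma 8 and descending induction along the sequence, $\operatorname{Ext}^{>0}_{\mathbb S}(\mathcal S_\alpha,N)=0$. Now (9) gives
$$\langle\mathcal G_{\nu,\sigma},\mathfrak S_\alpha\rangle=\dim_t\operatorname{Hom}_{\mathbb S}(\mathcal S_\alpha,N)\in\mathbb N[t].$$
By (2), this is Theorem A. ∎

## 6. Proofs of Theorems B and C

*Proof of Theorem B.* By [B, Theorem 7.6.6], $\mathsf H_{\eta|\mu}$ is a sum of terms $q^it^j\,\mathcal G_{\nu,\sigma}[x,Y;t^{-1}]$. By Theorem A and Lemma 1, its coefficients in the basis $\mathcal B_{\gamma|\lambda}$ lie in $\mathbb N[q,t^{\pm1}]$. They are polynomials, because this is a $\mathbb Z$-basis and $\mathsf H_{\eta|\mu}$ has coefficients in $\mathbb Z[q,t]$ [B, Corollary 7.7.2]. The last assertion follows from Lemma 1(c) and the Weyl symmetrization formula [B, Proposition 7.8.3]. ∎

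We need three classical facts about vexillary permutations.

- A unimodal (weakly increasing, then weakly decreasing) code $\alpha$ is vexillary. It satisfies the criterion [M, (1.32)], since $\alpha_k\ge\min(\alpha_i,\alpha_j)$ for $i<k<j$.
- If $\alpha$ is vexillary, then $\mathfrak S_\alpha=\mathcal D_\alpha$ (Lascoux–Schützenberger; see [RS]).
- A vexillary Schubert polynomial is a flagged Schur function [Wac; M, (4.9)]. For unimodal $\alpha$, it enumerates the semistandard tableaux of shape $\alpha_+$ in which a row of length $d$ has entries at most $\max\{j:\alpha_j\ge d\}$.

*Proof of Theorem C.* (a) If $\gamma^{op}$ is vexillary, then by (2) the coefficients of $\mathcal A_\gamma$ and $\mathcal B_\gamma$ agree, and Theorem A applies. This covers all unimodal $\gamma$. By [B, Proposition 6.6.8], the unimodal case of the conjecture is equivalent to the anti-unimodal case.

(b) The stable atoms are $\mathcal A_{\gamma|\lambda}=\mathcal A_{(\gamma;\lambda)}[x,Y]$ by [B, §7.7]. The vanishing in Lemma 1(b) also holds for atoms, by the same proof with $\mathcal D$ in place of $\mathfrak S$. So the coefficient of $\mathcal A_{\gamma|\lambda}$ in $f[x,Y]$ is $\langle f,\mathcal D_{(\gamma;\lambda)^{op}}\rangle$. For $r=1$, every $(\gamma;\lambda)$ is unimodal. Hence the stable atom coefficients are the coefficients in Theorem B.

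(c) In [B, Definition 6.3.1], take $\mathbf r=(1^l)$, $\eta=0$, $\sigma=\mathrm{id}$ and $\gamma\in-\mathbb N^l$. That definition then says that the coefficient of $F_\gamma(z;t^{-1})$ in $\mathfrak S_\alpha(z_1^{-1},\dots,z_l^{-1})$ is
$$t^{-h(\nu)}\langle\mathcal G_{\nu,\sigma},\mathfrak S_\alpha\rangle.$$
This lies in $\mathbb N[t^{-1}]$, by Theorem A and the bound $\operatorname{inv}\le h(\nu)$ of [B, Lemma 6.5.6]. Substitute $z_i=x_{l+1-i}^{-1}$, which sends $F_\gamma$ to $F_{-\gamma^{op}}$, and invert $t$. ∎

## 7. Proof of Theorem D

### 7.1 The conjecture

We follow [L] and [LP, §§2–5]. Put $X=x_1+\dots+x_m+Y$, and work in $\mathbb Q(q,t)[x_1,\dots,x_m]\otimes\Lambda(X)$. The Hecke operators $T_i$, $i<m$, are the same as in [B]. They act on the first factor.

For $a\in\mathbb N^m$, define $H_a=x^a$ if $a$ is weakly decreasing, and $H_{s_ia}=T_iH_a$ if $a_i>a_{i+1}$. Put $\operatorname{Inv}(a)=\#\{i<j:a_i<a_j\}$, and define
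$$\langle H_as_\lambda(X),\,H_bs_\mu(X)\rangle_m=\delta_{ab}\,\delta_{\lambda\mu}\,t^{\operatorname{Inv}(a)}.$$
The quadratic relation shows that each $T_i$ is self-adjoint for this form.

An $m$-partition is a pair $\Omega=(b;\mu)$ with $b\in\mathbb N^m$ and $\mu$ a partition. For weakly decreasing $b$, let $\beta=(b;\mu)_+$, with parts of $b$ listed before equal parts of $\mu$. Define
$$s^*_\Omega=\det\big(h_{\beta_i-i+j}[X+x_1+\dots+x_{k_i}]\big),$$
where $k_i$ is the number of parts of $b$ among the first $i$ parts of $\beta$. For general $b$, let $\Omega^+=(b_+;\mu)$. Then $s^*_\Omega=T_vs^*_{\Omega^+}$, where $v$ is the shortest permutation taking $b_+$ to $b$. Its length is $\operatorname{Inv}(b)$.

For $\Lambda=(a;\lambda)$, let $J_\Lambda=c_\Lambda P_\Lambda$ be the integral form $m$-symmetric Macdonald polynomial. Let $\varphi$ be the plethysm $X\mapsto X/(1-t)$ on the second factor. Lapointe's coefficients are
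$$K_{\Omega\Lambda}=t^{-\operatorname{Inv}(b)}\langle\varphi J_\Lambda,s_\Omega^*\rangle_m.$$

We use two results of Concha and Lapointe, both stated in [CL, §1]. Here $w_0$ is the longest element of $S_m$. The first is the inversion formula
$$t^{\binom m2}T_{w_0}^{-1}P_\Lambda=q^{|a|}t^{\operatorname{Inv}(a)}P_\Lambda(x_m/q,\dots,x_1/q,Y;q^{-1},t^{-1}).\tag{10}$$
The second is their reproducing kernel. After canceling its symmetric factor and rescaling $z$, it reads
$$t^{-\binom m2}T^{(x)}_{w_0}\,\frac{\prod_{i+j\le m}(1-tx_iz_j)}{\prod_{i+j\le m+1}(1-x_iz_j)}=\sum_at^{-\operatorname{Inv}(a)}H_a(x)H_a(z).\tag{11}$$

### 7.2 Translating the scalar product

Put
$$(f,g)=\langle\varphi\,t^{-\binom m2}T_{w_0}f,\ g\rangle_m.$$
Since $T_iT_{w_0}=T_{w_0}T_{m-i}$, we have $(f,T_ig)=(T_{m-i}f,g)$.

Take $k$ large. For $f\in\mathcal{FL}_{m+k}$, define the signed specialization of [B, §7.4]:
$$f^-=f[x_1,\,x_2-tx_1,\,\dots,\,x_m-tx_{m-1},\,(1-t)Y-tx_m,\,0,\dots,0].$$

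**Lemma 9.** If $b$ is weakly decreasing, then $(f^-,s^*_{(b;\mu)})$ is the coefficient of $\mathcal B_{b^{op}|\mu}$ in $f[x,Y]$.

*Proof.* Let $\hat g$ be obtained from $g$ by the substitution $x_i\mapsto z_{k+i}$, $X\mapsto z_1+\dots+z_k$. We claim that $(f^-,g)=\langle f,\hat g\rangle$.

For $\alpha\in\mathbb N^m$ and $\alpha'\in\mathbb N^k$,
$$\mathfrak h_{(\alpha;\alpha')}^-=\tilde{\mathfrak h}_\alpha\cdot h_{\alpha'}[(1-t)X],\qquad\tilde{\mathfrak h}_\alpha:=\prod_ih_{\alpha_i}[x_i+(1-t)(x_1+\dots+x_{i-1})].\tag{12}$$
The fraction in (11) equals $\sum_\alpha\tilde{\mathfrak h}_\alpha z^{\alpha^{op}}$. Hence, for a polynomial $g_1(x)$, the value $(\tilde{\mathfrak h}_\alpha,g_1)$ is the coefficient of $x^{\alpha^{op}}$ in $g_1$. Together with the Hall duality between complete and monomial symmetric functions, this proves the claim.

By [Wac], $\widehat{s^*_{(b;\mu)}}$ enumerates the semistandard tableaux of shape $\beta$ whose entries in row $i$ are at most $k+k_i$. Consecutive bounds differ by at most $1$. So, in a block of rows of equal length $d$, the bound on the last row implies the others. That bound is $k+\#\{j:b_j\ge d\}$.

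By the third fact in Section 6, $\widehat{s^*_{(b;\mu)}}$ is therefore the Schubert polynomial with the unimodal code $(0^{k-\ell(\mu)};\mu^{op};b)$. Now apply (2) and Lemma 1. ∎

### 7.3 Translating the Macdonald polynomial

Put $\kappa=a^{op}$. The nonsymmetric Macdonald polynomials of [CL] are obtained from those of [B] by reversing the variables and the index, and inverting $q$ and $t$. The same therefore holds for their monic partial symmetrizations:
$$P_\Lambda(x_m,\dots,x_1,Y;q^{-1},t^{-1})=E_{\emptyset|\lambda|\kappa}(Y,x;q,t).$$

The constant $c_\Lambda$ equals the constant $\Pi_{\emptyset,\lambda,\kappa}$ of [B, §7.4]. Indeed, by their arm and leg formulas, both are the product of the following factors:

- for $1\le j\le a_i$, the factor $1-q^{a_i-j+1}t^{g+1}$, where
$$g=\#\{h:j\le\lambda_h\le a_i\}+\#\{h>i:j\le a_h\le a_i\}+\#\{h<i:j-1\le a_h<a_i\};$$
- for $1\le j\le\lambda_i$, the factor $1-q^{\lambda_i-j}t^{g+1}$, where
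$$g=\#\{h>i:\lambda_h\ge j\}+\#\{h:j\le a_h<\lambda_i\}.$$

Combining (10) with [B, Corollary 7.4.6] and the rotation identity [B, Proposition 7.9.3] gives
$$t^{\binom m2}T_{w_0}^{-1}J_\Lambda=t^{\operatorname{Inv}(a)}q^{|a|}J_{\emptyset|\lambda|\kappa}(Y,x/q)=\frac{t^{\operatorname{Inv}(a)}}{x_1\cdots x_m}\,J_{\kappa+(1^m)|\lambda}(x,Y).\tag{13}$$

Let $\zeta=(\kappa+(1^m);\lambda^{op})$. By [B, Proposition 7.5.2 and Remark 7.5.3],
$$J_{\kappa+(1^m)|\lambda}=t^{n(\zeta_+)}\sum_\nu\operatorname{wt}(\nu)\,\mathcal G^-_{\nu,\sigma}(t^{-1}),\qquad\operatorname{wt}(\nu)=\prod_{u\in\operatorname{Des}\nu}q^{\operatorname{arm}(u)+1}t^{\operatorname{leg}(u)}.\tag{14}$$
Here $\nu$ runs over tuples of ribbons whose sizes, from top to bottom, are $\zeta_1,\zeta_2,\dots$. The $i$-th ribbon ends in a box $u_i$ of content $-1$, immediately to the left of the flag box numbered $i$. The set $\operatorname{Des}\nu$ consists of the upper boxes of the vertical dominoes.

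Form a new tuple $\tilde\nu$ as follows. Move the top $m$ ribbons to the bottom, keeping their order, and shift them one unit to the right. For $i\le m$, discard the old flag box numbered $i$, and declare $u_i$ to be a flag box. The result is a tuple of possibly ragged-right augmented ribbons [B, §7.2], of sizes $\tilde\zeta=(\lambda^{op};\kappa)$ from top to bottom. This rotation preserves the reading order, the attacking relation, arms and legs.

For $w\in S_m$, let $\sigma_w$ be a compatible permutation for $\tilde\nu$ that gives $u_i$ the flag number $w(i)$ for each $i\le m$.

**Lemma 10.**
$$T_w\big((x_1\cdots x_m)^{-1}\mathcal G^-_{\nu,\sigma}(t^{-1})\big)=t^{\ell(w)-\binom m2}\,\mathcal G^-_{\tilde\nu,\sigma_w}(t^{-1}).$$

*Proof.* First let $w=\mathrm{id}$. By [B, Proposition 6.7.9], each of the two signed polynomials is a sum over non-attacking flagged tableaux in the alphabet $1<\bar1<2<\bar2<\cdots$. A tableau $T$ has weight
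$$(-t)^{\#\text{negative entries}}\,t^{-\operatorname{inv}T}x^{|T|}.$$
Flag boxes numbered above $m$ exceed all entries and lie below no box, so they play no role.

In a tableau on $\nu$, we have $T(u_i)\le i$ for $i\le m$, and the boxes $u_1,\dots,u_m$ attack one another. This forces $T(u_i)=i$. These boxes contribute the factor $x_1\cdots x_m$ and $\binom m2$ mutual inversions.

Every other attacking pair that starts at $u_i$ ends at a flag box numbered above $i$. Such a pair imposes no condition and is not an inversion. Every attacking pair that ends at a discarded flag box is of this kind. The remaining conditions and inversions are exactly those for $(\tilde\nu,\sigma_{\mathrm{id}})$. This proves the case $w=\mathrm{id}$.

By [B, Proposition 6.7.6(a)], if flag boxes $i$ and $i+1$ have equal content and $i$ lies in the higher component, then $t^{-1}T_i$ exchanges their numbers. That result is stated for the injective specialization $X_j\mapsto x_j-tx_{j-1}$ for all $j$, with $x_0=0$.

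For $i<m$ it also holds for the specialization $f\mapsto f^-$. Indeed, as in (12), each of the two specializations sends $\mathfrak h_{(\alpha;\alpha')}$ to $\tilde{\mathfrak h}_\alpha$ times a factor that depends only on $\alpha'$ and is symmetric in $x_1,\dots,x_m$. So both intertwine $T_i$ with the same operator on flagged symmetric functions. Induction on $\ell(w)$ finishes the proof. ∎

### 7.4 Conclusion

Write $s^*_\Omega=T_vs^*_{\Omega^+}$ and put $w=w_0v^{-1}w_0$. Then
$$K_{\Omega\Lambda}=t^{-\ell(w)}\big(T_w\,t^{\binom m2}T_{w_0}^{-1}J_\Lambda,\ s^*_{\Omega^+}\big).$$
By (13), (14) and Lemmas 9 and 10, $K_{\Omega\Lambda}$ is the coefficient of $\mathcal B_{(b_+)^{op}|\mu}$ in
$$t^{e}\sum_\nu\operatorname{wt}(\nu)\,\mathcal G_{\tilde\nu,\sigma_w}[x,Y;t^{-1}],\qquad e=\operatorname{Inv}(a)+n(\zeta_+)-\binom m2.\tag{15}$$
Theorem A now gives $K_{\Omega\Lambda}\in\mathbb N[q,t^{\pm1}]$.

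It remains to show that (15) contains no negative power of $t$. Since $n(\zeta_+)=\sum_{i<j}\min(\zeta_i,\zeta_j)$, we have
$$e=\sum_{i<j}\min(\tilde\zeta_i,\tilde\zeta_j+1).$$
For a box $u$ of $\tilde\nu$, let $u^+$ be the next box of its ribbon, which may be the flag box of content $0$. For ribbons $i<j$, counted from the top, form triples $(u,y,u^+)$ as follows.

- If $\tilde\zeta_i\le\tilde\zeta_j$, let $y$ be a box of ribbon $i$, and let $u$ be the box of ribbon $j$ with the same content.
- If $\tilde\zeta_i>\tilde\zeta_j$, let $y$ be a box of ribbon $j$ or its flag box of content $0$, and let $u$ be the box of ribbon $i$ whose content is one less.

There are $e$ triples in all, and exactly $\operatorname{leg}(u)$ of them begin with a given box $u$.

In a tableau contributing to (15), every inversion is a pair $(u,y)$ or $(y,u^+)$ in one of these triples. Both pairs can be inversions only if the entry of $u$ exceeds that of $u^+$, which requires $u\in\operatorname{Des}\nu$. Therefore
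$$\operatorname{inv}T\le e+\sum_{u\in\operatorname{Des}\nu}\operatorname{leg}(u).$$
Hence (15) is polynomial in $t$, and $K_{\Omega\Lambda}\in\mathbb N[q,t]$. ∎

**Example.** Let $\Lambda=(1,0;2)$. For $\Omega=(3,0;\emptyset)$, $(0,3;\emptyset)$, $(0,0;3)$ and $(1,0;2)$, formula (15) gives $t^2$, $qt^2$, $qt$ and $1+q^2t^2$ respectively. These values agree with the example in [LP, §5].
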